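\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LG}{\mathcal{LG}}
\newcommand{\DG}{\mathcal{DG}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\noproof}{\begin{flushright}\ensuremath{\square}\end{flushright}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title{Stable ribbon graphs and the mod $p$ homology of finite covers of the moduli space of curves}
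\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute, in every degree, the growth of the mod $p$ Betti numbers of the mapping class group $\Gamma_{g,n}$ along chains of $p$-power index that exhaust the $p$-congruence subgroups. It vanishes except in degree $3g-3+n$, where it is the absolute value of the Euler characteristic. We also prove that every cohomology class of degree greater than $3g-3$, with finite coefficients, dies on a subgroup of finite index. This confirms the conjectured goodness of $\Gamma_{g,n}$ in those degrees. The proofs compare the ribbon graph complex with its deformation by stable ribbon graphs, and combine this with the vanishing theorem of Scholze and Reinecke for Siegel varieties of infinite level.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $\Gamma=\Gamma_{g,n}$ be the pure mapping class group of a surface of genus $g\geq2$ with $n$ punctures, and put $d:=3g-3+n$. The subgroups of finite index in $\Gamma$ correspond to the finite covers of the moduli space $\mathcal{M}_{g,n}$, which has complex dimension $d$. The rational homology of large covers is well understood. By work of Gromov \cite{gromov} and McMullen \cite{mcmullen}, the $\ell^2$-Betti numbers of $\Gamma$ vanish outside degree $d$. By L\"uck's theorem \cite{luck}, the rational Betti numbers in all other degrees therefore grow sublinearly in the index.

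That argument is analytic and says nothing about coefficients in $\F$. Whether the growth of homology depends on the characteristic is a basic question on $\ell^2$-invariants \cite{lucksurvey}, and for some groups it does \cite{aos}. For mapping class groups the best result that we know of is due to Abert, Bergeron, Fr\k{a}czyk and Gaboriau \cite[Theorem D]{abfg}. For $n=0$ they prove sublinear growth over every field in degrees at most $2g-2$. The virtual cohomological dimension is $4g-5$ \cite{harer}, so the degrees from $2g-1$ to $4g-5$ remain.

A second problem asks which classes survive in all finite covers. It is a longstanding conjecture, going back to Grothendieck, that $\Gamma$ is good in the sense of Serre \cite{serre}. This means that every class of positive degree with finite coefficients dies on a subgroup of finite index. The conjecture is known for $g\leq2$; see \cite{lochak}. For $n=0$ and large $g$, Harer's theorem gives it in degrees above $4g-5$. Reinecke \cite{reinecke} recovered that bound from $p$-adic geometry, using abelian level structures. In degree $4g-5$ itself, finite covers have a great deal of cohomology \cite{fullput}.

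The purpose of this paper is to push both bounds to the middle dimension. We show that
\[ \lim_{k\to\infty}\frac{\dim H_j(\Delta_k;\F)}{[\Gamma:\Delta_k]}=\begin{cases}|\chi(\Gamma)|, & j=d,\\ 0, & j\neq d,\end{cases} \]
for every chain $(\Delta_k)$ of $p$-power index that exhausts the $p$-congruence subgroups. So for these chains the growth in characteristic $p$ agrees with the growth in characteristic zero. We also show that the goodness conjecture holds in all degrees greater than $3g-3$.

Our graph complexes resemble those in Hamilton's treatment \cite{hamilton} of the compactifications of Kontsevich \cite{kontsevich} and Looijenga \cite{looi}. He regards their chain complex as a deformation of the ribbon graph complex. The new terms of the differential pinch simple closed curves, the deformation parameters record what has been collapsed, and discarding the new graphs returns the open moduli space. We make a similar comparison with coefficients that encode a tower of finite covers. We use the deformed graph complex directly, whereas Hamilton's description of it by a Lie algebra rests on invariant theory in characteristic zero. Each new graph is fixed by the Dehn twists about its pinched curves. This makes the new part of the complex small in a large cover, and allows us to control it by induction at infinite level.

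The comparison turns vanishing below the middle dimension into vanishing above it. Vanishing below the middle dimension comes from the theorem of Scholze \cite{scholze} and Reinecke \cite{reinecke}, applied to the Torelli map. Several other ideas are borrowed. The use of central twists to bound homology appears in \cite{abfg}. The passage from infinite level to growth rates is the method of Calegari and Emerton \cite{calegari}; see also \cite{blls}. An induction over the boundary with a similar purpose is made for Shimura varieties by Hansen and Johansson \cite{hansen}.

\subsection{Layout of the paper}

Section \ref{sec_arcs} recalls the facts about surfaces that we need. Section \ref{sec_graphs} introduces the marked graph complexes, filters the deformed complex by the pinched curves and derives an approximate Poincar\'e duality for finite covers. Section \ref{sec_infinite} proves vanishing theorems at infinite level. Section \ref{sec_growth} bounds the Betti numbers below the middle dimension. The two main theorems are stated and proved in Section \ref{sec_main}. A prime $p$ is fixed throughout. Modules are vector spaces over $\F$, and homology has coefficients in $\F$ unless others are shown. We write $b_j(\Delta):=\dim H_j(\Delta)$.

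\subsection{Arcs and curves}\label{sec_arcs}

Let $S$ be an oriented surface of genus $g$ with $n$ punctures, where $2-2g-n<0$. We allow $g\leq1$ here, as it occurs in inductions. Let $\T$ be the Teichm\"uller space of $S$, let $\Gamma=\Gamma(S)$ be its pure mapping class group and let $d=d(S):=3g-3+n$. All these groups are of type $FP_\infty$. For $g\geq2$, let $\Gamma[m]$ be the kernel of the action on the homology of the closed surface with coefficients in $\Z/m$. It is torsion-free for $m\geq3$. A reference for the standard material is \cite{farb}.

Suppose that $n\geq1$ and single out a puncture $x$. An \emph{arc} is an isotopy class of embedded arcs with both ends at $x$, not bounding an unpunctured disc. Systems of disjoint arcs are the simplices of a complex $\A$. A complementary region of an arc system is \emph{defective} unless it is a disc with at most one puncture. The systems that have a defective region form a subcomplex $\A_\infty$.

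\begin{theorem}[Harer \cite{harer}; see also \cite{hatcher}]\label{thm_arcs}
The complex $\A$ is contractible and has finitely many $\Gamma$-orbits of simplices. There is a $\Gamma$-equivariant homeomorphism $\A\setminus\A_\infty\cong\T$.
\end{theorem}
\noproof

We use two exact sequences. If $(g,n-1)$ is also of negative Euler characteristic, forgetting a puncture gives the Birman sequence
\begin{equation}\label{eqn_birman}
1\to N\to\Gamma_{g,n}\xrightarrow{f}\Gamma_{g,n-1}\to1,
\end{equation}
where $N$ is the fundamental group of the surface with $n-1$ punctures. Next, let $\sigma$ be a multicurve with $k$ components, and let $S_v$ be the components of its complement. The subgroup $\Gamma_\sigma^0$ that preserves each curve and each of its sides is normal of finite index in the stabilizer $\Gamma_\sigma$. It fits in a central extension
\begin{equation}\label{eqn_cut}
1\to\Z^k\to\Gamma^0_\sigma\to\prod_v\Gamma(S_v)\to1,
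\end{equation}
whose kernel is generated by the Dehn twists about $\sigma$. We have $d(S)=k+\sum_vd(S_v)$.

The \emph{congruence topology} on $\Gamma$ is defined by the kernels of the maps $\Gamma\to\Out(\pi_1S/K)$, for $K$ characteristic of finite index. The map $f$ is continuous for these topologies. We give a product of mapping class groups the product topology.

\begin{theorem}[{see Boggi \cite[\S4]{boggi}}]\label{thm_boggi}
Give $\Gamma_\sigma^0$ the topology induced by the congruence topology of $\Gamma$. Then the projection in \eqref{eqn_cut} is continuous, and the induced topology on $\Z^k$ is the full profinite topology.
\end{theorem}
\noproof

\section{The marked stable ribbon graph complex}\label{sec_graphs}

In this section we describe the deformed graph complex as a complex of $\Gamma$-modules and examine the part that is created by pinching. We assume that $n\geq1$.

\subsection{Marked graphs}

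An arc system has a dual graph, with one edge for each arc and one vertex for each complementary region. The boundary components of a region divide the half-edges at its vertex into cycles. The genus of the region is the genus defect of the vertex, and its number of punctures is the boundary defect. This is a stable ribbon graph in the sense of \cite{hamilton}, with one perimeter, together with a marking by $S$. Deleting an arc contracts the dual edge according to the rules given there. Thus $\A/\Gamma$ is the part of Looijenga's compactification on which only the perimeter at $x$ is nonzero. For $n=1$ it is Kontsevich's compactification.

\begin{defi}
The \emph{marked stable ribbon graph complex} $\LG$ is the simplicial chain complex of $\A$. The subcomplex of chains on $\A_\infty$ is denoted by $\DG$. The quotient $\G=\G(S):=\LG/\DG$ is the \emph{marked ribbon graph complex}. A graph with $e$ edges has degree $e-1$.
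\end{defi}

Since $\A$ is contractible, each $\Gamma$-module $V$ gives a long exact sequence of hyperhomology groups
\begin{equation}\label{eqn_les}
H_j(\Gamma;\DG\otimes V)\to H_j(\Gamma;V)\to H_j(\Gamma;\G\otimes V)\to H_{j-1}(\Gamma;\DG\otimes V).
\end{equation}
The same holds for any subgroup of $\Gamma$. A torsion-free subgroup $\Delta$ of finite index acts freely on $\T$. Hence $H_j(\Delta;\G)$ is the homology of the compact pair $(\A/\Delta,\A_\infty/\Delta)$, which is the Borel--Moore homology of the oriented $2d$-manifold $\T/\Delta$. Poincar\'e duality gives
\begin{equation}\label{eqn_pd}
H_j(\Delta;\G)\cong H^{2d-j}(\Delta).
\end{equation}
Under this isomorphism, transfer to a smaller subgroup corresponds to restriction.

\subsection{The filtration by pinched curves}

Let $\alpha$ be a simplex of $\A_\infty$. Push the boundary components of its defective regions slightly into those regions, and identify isotopic curves. The resulting curves are essential. Indeed, such a curve either does not separate $S$, or has a defective region on one side and the puncture $x$ and an arc on the other. We obtain a nonempty multicurve $\sigma(\alpha)$, disjoint from $\alpha$. These are the curves that are pinched on the cell $\alpha$.

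For a multicurve $\sigma$, let $W_\sigma$ be the component of $S\setminus\sigma$ that contains $x$. We regard it as a punctured surface.

\begin{lemma}\label{lem_filt}
The complex $\DG$ has a finite $\Gamma$-invariant filtration whose associated graded complex is $\bigoplus_\sigma\G(W_\sigma)$. The sum is over the nonempty multicurves all of whose curves are adjacent to $W_\sigma$. The group $\Gamma_\sigma^0$ acts on $\G(W_\sigma)$ through $\Gamma(W_\sigma)$.
\end{lemma}

\begin{proof}
The arc systems $\alpha$ with $\sigma(\alpha)=\sigma$ are exactly the arc systems on $W_\sigma$ that have no defective region in $W_\sigma$. Distinct arcs of $W_\sigma$ remain distinct in $S$, because $W_\sigma$ is $\pi_1$-injective. So these systems form a basis of $\G(W_\sigma)$.

Delete an arc from such a system. If no defective region appears in $W_\sigma$, the multicurve is unchanged and we obtain a term of the differential of $\G(W_\sigma)$. Otherwise the new subsurface $W_{\sigma'}$ is a component of $W_\sigma$ cut along a nonempty multicurve, so that $d(W_{\sigma'})<d(W_\sigma)$. It therefore suffices to filter by $d(W_{\sigma(\alpha)})$.
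\end{proof}

\subsection{Approximate duality}

We first record some elementary estimates.

\begin{lemma}\label{lem_elem}
Let $G$ be a group of type $FP_\infty$, let $\Delta$ be a subgroup of finite index and let $L$ be a finite-dimensional $\Delta$-module.
\begin{enumerate}
\item We have $\dim H_j(\Delta;L)\leq c_j[G:\Delta]\dim L$, where $c_j$ depends only on $G$ and $j$.
\item If $\Delta'$ is normal of $p$-power index in $\Delta$, then $\dim H_j(\Delta';L)\leq[\Delta:\Delta']\dim H_j(\Delta;L)$.
\item For any subgroup $G'$ of $G$, the group $H_j(\Delta\cap G';L)$ is a direct summand of $H_j(G';\operatorname{Ind}_\Delta^GL)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), restrict a free resolution of finite type from $G$ to $\Delta$. For (2), use Shapiro's lemma and the fact that all composition factors of $\F[\Delta/\Delta']$ are trivial. Part (3) follows from Mackey's formula and Shapiro's lemma.
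\end{proof}

A \emph{positive multitwist} is a product of positive powers of the Dehn twists about the curves of a nonempty multicurve. It has infinite order.

\begin{prop}\label{prop_duality}
Let $\Delta_0$ have finite index in $\Gamma$. There are a constant $C$ and positive multitwists $t_1,\ldots,t_r\in\Delta_0$ with the following property. If $\Delta$ is a torsion-free normal subgroup of finite index in $\Delta_0$, and $o_a$ is the order of $t_a$ in $\Delta_0/\Delta$, then for all $j$,
\[ |b_j(\Delta)-b_{2d-j}(\Delta)|\leq C\,\frac{[\Gamma:\Delta]}{\min_ao_a}. \]
\end{prop}

\begin{proof}
By \eqref{eqn_les} and \eqref{eqn_pd}, it is enough to prove such a bound for $\dim H_j(\Delta;\DG)$ when $j\leq2d$. Let $\alpha_1,\ldots,\alpha_r$ represent the $\Delta_0$-orbits of simplices of $\A_\infty$, and let $G_a\subset\Delta_0$ be the stabilizer of $\alpha_a$. Let $t_a\in\Delta_0$ be a positive power of the product of the twists about $\sigma(\alpha_a)$. It fixes each arc of $\alpha_a$ and is central in $G_a$.

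The group $G_a$ is commensurable with the product of the mapping class groups, relative to the boundary, of the regions of $\alpha_a$. So it is of type $FP_\infty$, and hence so is $G_a/\langle t_a\rangle$. Put $I_a:=[G_a:G_a\cap\Delta]$. Then $G_a\cap\Delta$ is an extension of a subgroup of index $I_a/o_a$ in $G_a/\langle t_a\rangle$ by $\langle t_a^{o_a}\rangle\cong\Z$. The Hochschild--Serre spectral sequence and Lemma \ref{lem_elem}(1) give
\[ \dim H_q(G_a\cap\Delta;\mathrm{or})\leq C'I_a/o_a\qquad(q\leq2d), \]
where $\mathrm{or}$ is the orientation character of $\alpha_a$ and $C'$ is independent of $\Delta$.

The $\Delta_0$-orbit of $\alpha_a$ consists of $[\Delta_0:\Delta]/I_a$ orbits of $\Delta$, and their stabilizers are conjugate in $\Delta_0$. It therefore contributes at most $C'[\Delta_0:\Delta]/o_a$ to each degree of the spectral sequence of the skeletal filtration of $\DG$. Summing over $a$ finishes the proof.
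\end{proof}

\section{Homology at infinite level}\label{sec_infinite}

In this section we pass to the limit over all congruence covers. We prove first that the homology of $\Gamma$ vanishes below the middle dimension, and then that the same is true of both graph complexes $\DG$ and $\G$.

\subsection{The Torelli map}

Let $g\geq2$ and fix an integer $\ell\geq3$ prime to $p$. Let $A_m$ be the quotient of the Siegel upper half-space by the principal congruence subgroup of level $\ell p^m$ in $\Sp_{2g}(\Z)$. Let $A_m^*$ be its Satake compactification, and let $\rho_m:A_m^*\to A_0^*$ be the projection.

Scholze \cite{scholze} proved that the tower of minimally compactified Siegel varieties has a perfectoid limit. Reinecke \cite{reinecke} proved that, in any tower of projective varieties with finite transition maps and a perfectoid limit, the cohomology of a constructible $\F$-sheaf vanishes in the limit above the dimension of its support. Choosing an isomorphism $\mathbb{C}\cong\mathbb{C}_p$ and a compatible system of connected components, we get the following statement.

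\begin{theorem}[Scholze, Reinecke]\label{thm_sr}
Let $\mathcal{F}$ be a constructible sheaf of $\F$-vector spaces on $A_0^*$. Then
\[ \varinjlim_mH^i(A_m^*;\rho_m^*\mathcal{F})=0\qquad\text{for } i>\dim\operatorname{supp}\mathcal{F}. \]
\end{theorem}
\noproof

\begin{cor}\label{cor_torelli}
Let $\Gamma=\Gamma_{g,0}$, and let $L$ be a finite-dimensional $\Gamma$-module. For $j<3g-3$, the direct limit of the groups $H_j(\Gamma[\ell p^m];L)$ under transfer is zero.
\end{cor}

\begin{proof}
Put $X_m:=\T/\Gamma[\ell p^m]$. This is a smooth variety of dimension $d$, on which $L$ defines a local system with finite monodromy. The period map $\tau:X_0\to A_0^*$ is quasi-finite by Torelli's theorem. Hence $\mathcal{F}:=\tau_!L=R\tau_!L$ is constructible, with support of dimension at most $d$.

The map $\Gamma\to\Sp_{2g}(\Z)$ is surjective, so $X_m=X_0\times_{A_0^*}A_m^*$. Base change and Poincar\'e duality give
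\[ H^{2d-j}(A_m^*;\rho_m^*\mathcal{F})\cong H_c^{2d-j}(X_m;L)\cong H_j(\Gamma[\ell p^m];L). \]
Pullback on the left corresponds to transfer on the right. Now apply Theorem \ref{thm_sr}.
\end{proof}

\subsection{Saturated modules}

For a profinite group $K$, let $C(K)$ be the module of locally constant functions $K\to\F$. We use two standard facts. If $K'$ is a closed subgroup, then the restriction of $C(K)$ to $K'$ is a direct sum of copies of $C(K')$. If $U$ is a discrete $K$-module, then
\begin{equation}\label{eqn_absorb}
C(K)\otimes U\cong C(K)^{\oplus\dim U}.
\end{equation}
A module is \emph{locally finite} if it is the union of its finite-dimensional submodules.

\begin{defi}
Let $\Gamma$ be a finite product of pure mapping class groups, with congruence completion $\check\Gamma$, and put $\CC:=C(\check\Gamma)$. A $\Gamma$-module is \emph{saturated} if it is a direct summand of $\CC\otimes U$ for some locally finite module $U$.
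\end{defi}

\begin{lemma}\label{lem_sat}
Let $V$ be a saturated $\Gamma$-module, and let $G$ be a subgroup of $\Gamma$ with the induced topology.
\begin{enumerate}
\item Let $q:G\to\Gamma'$ be a continuous surjection onto a product of pure mapping class groups, with kernel $K$ of type $FP_\infty$. Then $H_t(K;V)$ is a saturated $\Gamma'$-module for every $t$.
\item If $G\cong\Z^k$ and its induced topology is the full profinite one, then $H_t(G;V)=0$ for $t<k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $V=\CC\otimes U$. Let $\overline G$ be the closure of $G$ in $\check\Gamma$, so that $\CC$ restricts to a sum of copies of $C(\overline G)$.

For (1), put $\CC':=C(\check\Gamma')$. By continuity, $q^*\CC'$ is a discrete $\overline G$-module. By \eqref{eqn_absorb}, $V$ is a direct summand of $q^*\CC'\otimes V$ as a $G$-module. So $H_t(K;V)$ is a direct summand of $\CC'\otimes H_t(K;V)$. The module $H_t(K;V)$ is locally finite, because $V$ is locally finite and $K$ is of type $FP_\infty$.

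For (2), note that $U$ is a discrete module over $\overline G=\hat\Z^k$. So $V$ restricts to a sum of copies of $C(\hat\Z^k)$. Poincar\'e duality gives
\[ H_t(\Z^k;C(\hat\Z^k))\cong\varinjlim_mH^{k-t}(m\Z^k), \]
where the limit is over restriction maps. It vanishes for $t<k$.
\end{proof}

\begin{prop}\label{prop_open}
Let $V$ be a saturated module over $\Gamma=\prod_v\Gamma(S_v)$. Then $H_j(\Gamma;V)=0$ for $j<\sum_vd(S_v)$.
\end{prop}

\begin{proof}
The restriction of $V$ to one factor is saturated. By Lemma \ref{lem_sat}(1), the homology of that factor with coefficients in $V$ is saturated over the product of the others. The Hochschild--Serre spectral sequence thus reduces us to a single group $\Gamma_{g,n}$. We fix $g$ and use induction on $n$.

For $(g,n)=(0,3)$ there is nothing to prove. For $(1,1)$ we need $H_0(\Gamma;V)=0$. This follows from Theorem \ref{thm_boggi} and Lemma \ref{lem_sat}(2), applied to a Dehn twist.

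Suppose that $g\geq2$ and $n=0$. Put $\CC_0:=\varinjlim_m\F[\Gamma/\Gamma[\ell p^m]]$, regarded as a space of functions on $\Gamma$. Corollary \ref{cor_torelli} says that $H_j(\Gamma;\CC_0\otimes L)=0$ for $j<d$ and finite-dimensional $L$. Passing to direct limits, the same holds for locally finite $L$. By \eqref{eqn_absorb}, $V$ is a direct summand of $\CC_0\otimes V$, and the claim follows.

In the remaining cases we use \eqref{eqn_birman}. Pushing the puncture along a suitable simple closed curve gives an element of $N$ that is a Dehn twist or a quotient of two distinct commuting Dehn twists. By Theorem \ref{thm_boggi} and Lemma \ref{lem_sat}(2), the coinvariants of this element on $V$ vanish. Hence $H_0(N;V)=0$. The modules $H_t(N;V)$ are saturated over $\Gamma_{g,n-1}$, so by induction $H_s(\Gamma_{g,n-1};H_t(N;V))=0$ unless $t\geq1$ and $s\geq d-1$.
\end{proof}

\subsection{Vanishing for the graph complexes}

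The graphs that are added in the deformation are built from ribbon graphs on smaller surfaces. This allows the following induction.

\begin{prop}\label{prop_graphs}
Let $n\geq1$, and let $V$ be a saturated module over $\Gamma=\Gamma(S)$. Then
\[ H_j(\Gamma;\DG\otimes V)=0\quad\text{and}\quad H_j(\Gamma;\G\otimes V)=0\qquad\text{for } j<d. \]
\end{prop}

\begin{proof}
We use induction on $d$, the case $d=0$ being empty. The second assertion follows from the first, by \eqref{eqn_les} and Proposition \ref{prop_open}.

For the first, Lemma \ref{lem_filt} and Shapiro's lemma reduce us to the groups $H_j(\Gamma_\sigma;\G(W)\otimes V)$, where $W=W_\sigma$. By the Hochschild--Serre spectral sequence, it is enough to prove that they vanish for $j<d$ with $\Gamma_\sigma^0$ in place of $\Gamma_\sigma$.

Let $k$ be the number of curves in $\sigma$. Let $\Gamma'$ be the product of the mapping class groups of the components of $S\setminus\sigma$ other than $W$, and let $d'$ be the sum of their dimensions. Thus $d=d(W)+d'+k$. By \eqref{eqn_cut}, the kernel $K$ of $\Gamma_\sigma^0\to\Gamma(W)$ is an extension of $\Gamma'$ by $\Z^k$. In particular it is of type $FP_\infty$.

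By Theorem \ref{thm_boggi} and Lemma \ref{lem_sat}, the modules $H_u(\Z^k;V)$ vanish for $u<k$ and are saturated over $\Gamma'$. Proposition \ref{prop_open} then gives
\[ H_t(K;V)=0\qquad\text{for } t<k+d'. \]
The same theorem and lemma show that each $H_t(K;V)$ is saturated over $\Gamma(W)$.

Since $K$ acts trivially on $\G(W)$, there is a spectral sequence
\[ H_s\bigl(\Gamma(W);\G(W)\otimes H_t(K;V)\bigr)\Longrightarrow H_{s+t}(\Gamma_\sigma^0;\G(W)\otimes V). \]
We have $d(W)<d$, so by induction the terms with $s<d(W)$ vanish. Every nonzero term therefore has $s+t\geq d(W)+k+d'=d$.
\end{proof}

\section{Growth below the middle dimension}\label{sec_growth}

In this section we convert Corollary \ref{cor_torelli} into a bound at finite level and extend the bound to punctured surfaces. From now on $g\geq2$.

\subsection{Abelian level structures}

Let $G$ be the principal congruence subgroup of level $p^2$ in $\Sp_{2g}(\Z_p)$, and let $G_m$ be the one of level $p^m$, for $m\geq2$. The Iwasawa algebra $\Lambda:=\F[[G]]$ is a Noetherian domain. A finitely generated $\Lambda$-module $M$ therefore has a rank, which is additive in exact sequences. Write $M_m:=M\otimes_\Lambda\F[G/G_m]$.

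\begin{theorem}[{Harris \cite{harris}; see \cite[Theorem 2.1]{blls}}]\label{thm_harris}
For a finitely generated $\Lambda$-module $M$,
\[ \dim M_m=\bigl(\operatorname{rank}M+O(p^{-m})\bigr)[G:G_m]. \]
\end{theorem}
\noproof

\begin{lemma}\label{lem_abelian}
Let $\Gamma=\Gamma_{g,0}$, and let $L$ be a finite-dimensional $\Gamma$-module. For $j<3g-3$,
\[ \dim H_j(\Gamma[p^m];L)=O\bigl(p^{-m}[\Gamma:\Gamma[p^m]]\bigr). \]
\end{lemma}

\begin{proof}
The group $\Gamma':=\Gamma[\ell p^2]$ has dense image in $G$. Let $P_\bullet$ be a free resolution of $\F$ over $\Gamma'$ of finite type, and put
\[ E^\bullet:=\operatorname{Hom}_{\Gamma'}(P_\bullet,L^*\otimes\Lambda). \]
This is a complex of finitely generated free right $\Lambda$-modules, whose differential we call $\delta$. By Shapiro's lemma, $E^\bullet_m$ computes $H^\bullet(\Gamma[\ell p^m];L^*)$, and the transition maps induce corestriction.

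Inverse limits of finite groups are exact. So $H^j(E^\bullet)$ is the inverse limit of the groups $H^j(E_m^\bullet)$, which is dual to the direct limit in Corollary \ref{cor_torelli}. Hence $H^j(E^\bullet)=0$ for $j<3g-3$.

Taking cokernels commutes with base change, so
\[ \dim H^j(E_m^\bullet)=\dim(\coker\delta^{j-1})_m+\dim(\coker\delta^j)_m-\dim E^{j+1}_m. \]
The corresponding combination of ranks is the rank of $H^j(E^\bullet)$, which is zero. Theorem \ref{thm_harris} now gives the required bound for $\Gamma[\ell p^m]$.

Finally, $\Gamma[p^m]/\Gamma[\ell p^m]$ is the fixed finite group $\Sp_{2g}(\Z/\ell)$. The Hochschild--Serre spectral sequence bounds $\dim H_j(\Gamma[p^m];L)$ by a constant times $\sum_{q\leq j}\dim H_q(\Gamma[\ell p^m];L)$.
\end{proof}

\subsection{The $p$-congruence subgroups}

\begin{defi}
Put $\pi_{(0)}:=\pi_1S$ and $\pi_{(i+1)}:=\pi_{(i)}^p[\pi_{(i)},\pi_{(i)}]$. For $i\geq1$, the \emph{$p$-congruence subgroup} $\Gamma(i)$ is the kernel of $\Gamma\to\Out(\pi_1S/\pi_{(i)})$.
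\end{defi}

The quotient $\Gamma(1)/\Gamma(i)$ is a $p$-group, because the automorphisms of a finite $p$-group that act trivially on its Frattini quotient form a $p$-group. We have $\Gamma(i)\subset\Gamma[p^i]$, and $\Gamma(1)=\Gamma[p]$ when $n=0$. The map $f$ of \eqref{eqn_birman} sends $\Gamma_{g,n}(i)$ into $\Gamma_{g,n-1}(i)$. The intersection of all the $\Gamma(i)$ is trivial. Indeed, an element of it preserves every conjugacy class of $\pi_1S$, since that group is conjugacy $p$-separable \cite{paris}, and such an element is trivial \cite{grossman}.

\begin{prop}\label{prop_low}
Let $L$ be a finite-dimensional module over $\Gamma=\Gamma_{g,n}$. For $j<d$,
\[ \lim_{i\to\infty}\frac{\dim H_j(\Gamma(i);L)}{[\Gamma:\Gamma(i)]}=0. \]
\end{prop}

\begin{proof}
For $n=0$, the group $\Gamma(i)$ is normal of $p$-power index in $\Gamma[p^i]$. The claim follows from Lemmas \ref{lem_elem}(2) and \ref{lem_abelian}.

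Let $n\geq1$, and assume the result for $\overline\Gamma:=\Gamma_{g,n-1}$. Fix $i$. In the notation of \eqref{eqn_birman}, put $N':=N\cap\Gamma(i)$ and $Q:=f(\Gamma(i))$. For $m\geq i$ put
\[ \Delta^m:=\Gamma(i)\cap f^{-1}(\overline\Gamma(m)),\qquad Q^m:=Q\cap\overline\Gamma(m). \]
Then $\Delta^m$ is an extension of $Q^m$ by $N'$, and $[\Gamma:\Delta^m]=[N:N'][\overline\Gamma:Q^m]$. The Hochschild--Serre spectral sequence gives
\[ \dim H_j(\Delta^m;L)\leq\sum_{q\geq0}\dim H_{j-q}(Q^m;H_q(N';L)). \]

Each $H_q(N';L)$ is a finite-dimensional $Q$-module that does not depend on $m$. For $q\geq1$ we have $j-q<d-1$. By induction and Lemma \ref{lem_elem}(3), these terms are $o([\overline\Gamma:Q^m])$ as $m\to\infty$. By Lemma \ref{lem_elem}(1), the term with $q=0$ is at most $c_j[\overline\Gamma:Q^m]\dim L$, where $c_j$ depends only on $\overline\Gamma$.

The group $\Gamma(m)$ is normal of $p$-power index in $\Delta^m$. Lemma \ref{lem_elem}(2) therefore gives
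\[ \limsup_{m\to\infty}\frac{\dim H_j(\Gamma(m);L)}{[\Gamma:\Gamma(m)]}\leq\frac{c_j\dim L}{[N:N\cap\Gamma(i)]}. \]
The right side tends to zero with $i$, because $N$ is infinite and the $\Gamma(i)$ have trivial intersection.
\end{proof}

\section{The main theorems}\label{sec_main}

In this section we combine the preceding results. We begin by specifying the chains of subgroups to which the first theorem applies.

\begin{defi}
A \emph{deep $p$-chain} in $\Gamma$ is a sequence $\Delta_0\supset\Delta_1\supset\cdots$ of subgroups of finite index such that:
\begin{enumerate}
\item each $\Delta_k$ is normal of $p$-power index in $\Delta_0$;
\item each $\Gamma(i)$ contains some $\Delta_k$.
\end{enumerate}
\end{defi}

Every subgroup $\Delta$ of finite index contains such a chain, namely $\Delta_k=\Delta\cap\Gamma(k+1)$. The lower $p$-central series and the $p$-derived series of any subgroup of finite index in $\Gamma(1)$ are further examples.

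\begin{theorem}\label{thm_growth}
Let $g\geq2$ and $n\geq0$, and let $(\Delta_k)$ be a deep $p$-chain in $\Gamma=\Gamma_{g,n}$. Then
\[ \lim_{k\to\infty}\frac{\dim H_j(\Delta_k;\F)}{[\Gamma:\Delta_k]}=\begin{cases}\dfrac{(2g-3+n)!}{(2g-2)!}\cdot\dfrac{|B_{2g}|}{2g}, & j=3g-3+n,\\[2ex] 0, & \text{otherwise},\end{cases} \]
where $B_{2g}$ is the Bernoulli number.
\end{theorem}

\begin{theorem}\label{thm_good}
Let $g\geq2$ and $n\geq0$. Let $\Delta$ have finite index in $\Gamma_{g,n}$, and let $M$ be a finite abelian group on which $\Delta$ acts. If $i>3g-3$, then every class in $H^i(\Delta;M)$ restricts to zero on some subgroup of finite index.
\end{theorem}

The first theorem has the following consequence.

\begin{cor}
Along a deep $p$-chain, the normalized Betti numbers over $\F$ and over $\mathbb{Q}$ have the same limit in every degree. For every $j$, the minimal number of generators of the $p$-primary torsion subgroup of $H_j(\Delta_k;\Z)$ is $o([\Gamma:\Delta_k])$.
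\end{cor}

\begin{proof}
Rational Betti numbers are at most the mod $p$ ones, so their normalized limits vanish for $j\neq d$. The Euler characteristic then determines the limit for $j=d$. The last assertion follows from the universal coefficient theorem.
\end{proof}

\begin{rem}
These results have limits. The theorem of \cite{abfg}, in its smaller range of degrees, applies to all Farber sequences and also bounds the order of the torsion subgroup. We obtain neither of these refinements. Theorem \ref{thm_good} leaves the goodness conjecture open in degrees at most $3g-3$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm_growth}]
Call a sequence of numbers \emph{negligible} if it is $o([\Gamma:\Delta_k])$. The $\Delta_k$ have trivial intersection. After discarding finitely many terms other than $\Delta_0$, we may assume that $\Delta_k\subset\Gamma[p^2]$ for $k\geq1$. These groups are then torsion-free and act trivially on the mod $p$ homology of the closed surface.

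First let $j<d$. For fixed $i$ and large $k$, the group $\Delta_k$ is normal of $p$-power index in $\Delta_0\cap\Gamma(i)$. Parts (2) and (3) of Lemma \ref{lem_elem} give
\[ \frac{b_j(\Delta_k)}{[\Gamma:\Delta_k]}\leq\frac{b_j(\Delta_0\cap\Gamma(i))}{[\Gamma:\Delta_0\cap\Gamma(i)]}\leq\frac{\dim H_j(\Gamma(i);\F[\Gamma/\Delta_0])}{[\Gamma:\Gamma(i)]}. \]
By Proposition \ref{prop_low}, $b_j(\Delta_k)$ is negligible.

Next let $j>d$ and $n\geq1$. The multitwists of Proposition \ref{prop_duality} have infinite order, so their orders in $\Delta_0/\Delta_k$ tend to infinity. Hence $b_j(\Delta_k)-b_{2d-j}(\Delta_k)$ is negligible. Since $2d-j<d$, so is $b_j(\Delta_k)$.

Now let $n=0$. Let $\tilde\Delta_k$ be the preimage of $\Delta_k$ in $\Gamma_{g,1}$, which has the same index and is torsion-free for $k\geq1$. The Birman sequence gives a spectral sequence
\[ E^2_{s,q}=H_s(\Delta_k)\otimes H_q(\pi_1S)\Longrightarrow H_{s+q}(\tilde\Delta_k). \]
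It shows that $b_j(\tilde\Delta_k)$ is negligible for $j<3g-3$.

An essential curve on the once-punctured surface remains essential on the closed surface. So a positive multitwist of $\Gamma_{g,1}$ maps to a positive multitwist of $\Gamma_{g,0}$, and its order modulo $\tilde\Delta_k$ tends to infinity. We may therefore apply Proposition \ref{prop_duality} to $\Gamma_{g,1}$, for which the real dimension is $6g-4$. It shows that $b_j(\tilde\Delta_k)$ is negligible for $j>3g-1$.

No differential leaves the top row $q=2$. The only differentials that enter $E_{s,2}$ come from $E_{s+2,1}$ and $E_{s+3,0}$. Hence
\[ b_s(\Delta_k)\leq b_{s+2}(\tilde\Delta_k)+2g\,b_{s+2}(\Delta_k)+b_{s+3}(\Delta_k). \]
All these numbers vanish for $s>6g-6$. By descending induction on $s$, the sequence $b_s(\Delta_k)$ is negligible for $s>3g-3$.

We have shown in all cases that $b_j(\Delta_k)$ is negligible for $j\neq d$. Since
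\[ \sum_j(-1)^jb_j(\Delta_k)=[\Gamma:\Delta_k]\,\chi(\Gamma), \]
the limit in degree $d$ is $|\chi(\Gamma)|$. Its value is given by the formula of Harer and Zagier \cite{hz}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_good}]
By passing to a subgroup that acts trivially on $M$ and using a composition series, we reduce to the case $M=\F$. Let $V_n:=C(\hat\Gamma_{g,n})$, where the hat denotes profinite completion. The group $H^i(\Gamma_{g,n};V_n)$ is the direct limit of the $H^i(\Delta)$ under restriction, over all subgroups of finite index. We must show that it vanishes for $i>3g-3$.

The kernel $N$ in \eqref{eqn_birman} is a nonabelian free group or a surface group. It is therefore good, and $\hat N$ has trivial centre. By the latter property the sequence remains exact after profinite completion \cite{anderson}. So $V_n$ restricts to a sum of copies of $C(\hat N)$, and goodness of $N$ gives
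\begin{equation}\label{eqn_fibre}
H^0(N;V_n)=V_{n-1},\qquad H^t(N;V_n)=0\quad(t>0).
\end{equation}
It follows that $H^i(\Gamma_{g,n};V_n)$ is independent of $n$. We take $n=1$, so that $\Gamma=\Gamma_{g,1}$ and $d=3g-2$.

By \eqref{eqn_absorb}, the modules $V_1$ and $V_0$ are saturated. Here $N$ is a closed surface group. By Poincar\'e duality for $N$ and \eqref{eqn_fibre}, the homology $H_t(N;V_1)$ is $V_0$ for $t=2$ and is zero otherwise. Proposition \ref{prop_open} for $\Gamma_{g,0}$ now gives
\[ H_j(\Gamma;V_1)\cong H_{j-2}(\Gamma_{g,0};V_0)=0\qquad\text{for } j\leq d. \]
Proposition \ref{prop_graphs} gives $H_{j-1}(\Gamma;\DG\otimes V_1)=0$ in the same range. By the exact sequence \eqref{eqn_les},
\[ H_j(\Gamma;\G\otimes V_1)=0\qquad\text{for } j\leq d. \]

This group is the direct limit of the $H_j(\Delta;\G)$ under transfer, over the torsion-free normal subgroups of finite index. By \eqref{eqn_pd} it is isomorphic to $H^{2d-j}(\Gamma;V_1)$. Hence $H^i(\Gamma;V_1)=0$ for $i\geq d=3g-2$, as required.
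\end{proof}

\end{document}
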